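\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theor}{Theorem}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Sz}{\mathbf{S}_0}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\Sl}{\mathscr{S}_{\mathrm{line}}}
\newcommand{\Spt}{\mathscr{S}_{\mathrm{pts}}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\csubset}{\subset\!\subset}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\artanh}{artanh}

\title{\textbf{Regularity up to the line defects in the singular limit\\ of a three-dimensional Landau-de Gennes model}}
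\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study local minimizers of the Landau-de Gennes energy in three dimensions, as the elastic constant vanishes, with no assumption on their energy, their size or their boundary values. A subsequence always converges to a harmonic map, away from disjoint straight lines and isolated points. These defects are separated from one another by a universal fraction of their distance from the boundary. In particular, point defects cannot accumulate on a line defect. At every point of a line defect, the limit map is a planar disclination of index one half, up to an error which is linear in the distance from the line. The proof rests on a classification of the minimizing tangent maps along the line.
\end{abstract}

\section{Introduction}

\subsection{The Landau-de Gennes functional}

In the Landau-de Gennes theory, a nematic liquid crystal in an open set $\Omega\subseteq\R^3$ is described by a map into the space $\Sz$ of symmetric traceless $3\times3$ matrices. Its energy is
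\[
 E_\eps(Q,U):=\int_U e_\eps(Q),\qquad e_\eps(Q):=\frac12|\nabla Q|^2+\frac{f(Q)}{\eps^2},\qquad
 f(Q):=k_0-\frac a2\tr Q^2-\frac b3\tr Q^3+\frac c4(\tr Q^2)^2 ,
\]
where $a,b,c>0$ and $k_0$ is such that $\min f=0$. The potential vanishes on the projective plane
\[
 \NN=\left\{s_*\left(u^{\otimes2}-\tfrac13\Id\right): u\in\Sph\right\},\qquad s_*:=\frac{b+\sqrt{b^2+24ac}}{4c}.
\]
We call $Q\in H^1_\loc(\Omega,\Sz)$ a \emph{local minimizer} if no compactly supported perturbation lowers its energy. This covers the minimizers for any boundary condition.

Majumdar and Zarnescu~\cite{MZ} analysed the limit $\eps\to0$ for minimizers of bounded energy, which only develop point defects. Line defects were obtained by Canevari~\cite{Can}, under the assumption
\begin{equation}\label{H}\tag{H}
 E_\eps(Q_\eps,\Omega)\le M(|\log\eps|+1),\qquad \|Q_\eps\|_{L^\infty(\Omega)}\le M .
\end{equation}
He proved that a subsequence converges to a harmonic map $Q_0$ away from a set $\Sl$, which is locally a finite union of segments and may have branching points. The map $Q_0$ is smooth outside a further set $\Spt$, which is locally finite \emph{in $\Omega\setminus\Sl$}.

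Under the same assumption, Fu, Wang and Wang~\cite{FWW} proved uniform bounds in $W^{1,p}_\loc$ for $p<2$, and uniform local bounds on the potential energy. Canevari, Fu and Wang~\cite{CFW1} extended the convergence theorem to all dimensions and to all vacuum manifolds with finite fundamental group. For suitable boundary data, $\Sl$ is known to minimize length: see Canevari and Orlandi~\cite{CO}, Canevari, Fu and Wang~\cite{CFW2}, and~\cite{BSV} for $p$-harmonic maps.

These convergence theorems do not describe $Q_0$ near $\Sl$. They allow infinitely many point defects to accumulate on a line, and they do not identify the blow-ups of $Q_0$ there. To our knowledge, such a description was available only for planar domains, where Golovaty and Montero~\cite{GM} proved that $Q_0$ is asymptotic to a closed geodesic at the defect (see also~\cite{MRV}).

\subsection{Main results}

We remove~\eqref{H}, and we describe the limit map near every point of $\Sl$. Given cylindrical coordinates $(r,\theta,z)$, set
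\[
 m(\theta):=\left(\cos\tfrac\theta2,\ \sin\tfrac\theta2,\ 0\right),\qquad \kappa_*:=\frac\pi2 s_*^2 .
\]

\begin{theor}\label{th:main}
 Let $\Omega\subseteq\R^3$ be open, let $\eps_n\to0$, and let $Q_{\eps_n}$ be any local minimizers of $E_{\eps_n}$ in $\Omega$. There exist a subsequence, disjoint relatively closed sets $\Sl,\Spt\subseteq\Omega$ and a smooth map $Q_0\colon\Omega\setminus(\Sl\cup\Spt)\to\NN$ with the following properties. The constants $\sigma,C>0$ are absolute.
 \begin{enumerate}[label=(\roman*)]
 \item $Q_{\eps_n}\to Q_0$ strongly in $H^1_\loc(\Omega\setminus\Sl)$ and locally uniformly in $\Omega\setminus(\Sl\cup\Spt)$. The measures $|\log\eps_n|^{-1}e_{\eps_n}(Q_{\eps_n})\dd x$ converge weakly$^*$ in $\Omega$ to $\kappa_*\HH^1|_{\Sl}$. The map $Q_0$ minimizes the Dirichlet energy among $\NN$-valued maps that agree with it outside a compact subset of $\Omega\setminus\Sl$.
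 \item Let $B_\rho(x_0)\subseteq\Omega$. The set $(\Sl\cup\Spt)\cap B_{\sigma\rho}(x_0)$ equals $\{x_0\}$ if $x_0\in\Spt$, and is a diameter of $B_{\sigma\rho}(x_0)$ if $x_0\in\Sl$. In particular, $\Sl$ does not branch and $\Spt$ is locally finite in the whole of $\Omega$.
 \item In the latter case, take cylindrical coordinates about the diameter. Then $Q_0=s_*(u^{\otimes2}-\frac13\Id)$ in $B_{\sigma\rho}(x_0)$, where $u(r,\theta+2\pi,z)=-u(r,\theta,z)$ and
 \begin{equation}\label{expansion}
  |u-R(z)m|+|\partial_\theta(u-R(z)m)|\le \frac{Cr}{\rho},\qquad |\partial_ru|+|\partial_zu|+|R'|\le\frac C\rho .
 \end{equation}
 Here $R$ is a curve in $\mathrm{SO}(3)$, of class $C^{1,\alpha}$ for every $\alpha<1$.
 \end{enumerate}
\end{theor}

Thus $Q_0$ has a unique tangent map at each point of $\Sl$, and this is a planar disclination of index one half. The power of $r$ in~\eqref{expansion} is the best one can expect from the harmonic map equation, as the solution $u=m(\theta+2x_1)$ shows. If $\Omega=\R^3$ and $\Sl\ne\emptyset$, letting $\rho\to\infty$ shows that $\Sl$ is a single line, $\Spt$ is empty and $u=Rm$ for a constant $R$. This applies to the blow-downs of any entire local minimizer of $E_1$.

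The first ingredient is that~\eqref{H} always holds in the interior. As a by-product, the estimates of~\cite{FWW} are unconditional as well.

\begin{prop}\label{prop:universal}
 There is $C=C(a,b,c)$ such that, for $0<\eps\le\rho$, every local minimizer $Q$ of $E_\eps$ in $B_{4\rho}$ satisfies
 \[
  \|Q\|_{L^\infty(B_\rho)}\le C,\qquad E_\eps(Q,B_\rho)\le C\rho\left(1+\log\frac\rho\eps\right).
 \]
\end{prop}

The second ingredient concerns harmonic maps alone. Let $L$ be the $z$-axis. We call a set or a function \emph{axial} if it is invariant under rotations about $L$. A \emph{director field} on an open axial set $U$ is an $\Sph$-valued map $u$, of class $H^1_\loc$ on the double cover of $U\setminus L$, such that $u(r,\theta+2\pi,z)=-u(r,\theta,z)$. It is \emph{minimizing} in $U$ if it has least Dirichlet energy among director fields that agree with it outside a compact subset of $U\setminus L$. Nothing is assumed about the behaviour of $u$ near $L$.

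\begin{prop}\label{prop:regularity}
 There are absolute constants $\sigma,C>0$ such that every minimizing director field in $B_\rho$ is smooth in $B_{\sigma\rho}\setminus L$ and satisfies~\eqref{expansion} there, with $R\in C^{1,\alpha}$ for every $\alpha<1$.
\end{prop}

The proof is by blow-up, using the renormalized energy
\[
 \EE(u,V):=\int_V\left(|\nabla u|^2-\frac1{4r^2}\right)\dd x .
\]
The main difficulty is that there are homogeneous harmonic director fields of finite, non-zero renormalized energy. They come from the Gauss maps of the constant mean curvature ``bubbletons'' of Sterling and Wente~\cite{SW}. We show that no such field is minimizing, by means of two incompatible bounds.

\begin{prop}\label{prop:tangent}
 Let $u$ be a minimizing director field in $\R^3$, homogeneous of degree zero, and set $W:=\EE(u,B_1)$. Then
 \begin{enumerate}[label=(\roman*)]
 \item $W\le\frac{13}{2}\left(1+\frac{\pi^2}{4}\right)\pi<22.54\,\pi$;
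 \item either $W=0$ or $W\ge16\sqrt2\,\pi>22.62\,\pi$.
 \end{enumerate}
 Hence $W=0$, and $u=Rm$ for some $R\in\mathrm{SO}(3)$.
\end{prop}

For (i), we contract $u$ onto a randomly rotated disclination by M\"obius transformations. Contracting by M\"obius maps and averaging over rotations is the device by which Brezis, Coron and Lieb~\cite{BCL} excluded point singularities of higher degree; in our setting the centre of contraction has to wind around $L$. For (ii), we use the integrability of the sinh-Gordon equation, whose relevance to the planar Landau-de Gennes problem was noticed in~\cite{GM}.

\subsection{Concluding remarks and open questions}

All our statements are interior ones, and they do not describe $Q_\eps$ inside the defect cores. We expect $R$ to be smooth, but we only prove $C^{1,\alpha}$ regularity. Proposition~\ref{prop:tangent} uses the round metric of $\NN$ in an essential way, and we do not know whether it has an analogue for other vacuum manifolds or for unequal elastic constants.

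\medskip
Section~\ref{sect:prelim} collects known facts, and Section~\ref{sect:extension} contains the constructions of comparison maps. In Section~\ref{sect:compactness} we prove Proposition~\ref{prop:universal} and study the set $\Sl$. Section~\ref{sect:director} develops the regularity theory for minimizing director fields, and Section~\ref{sect:tangent} proves Proposition~\ref{prop:tangent}. The proofs of Proposition~\ref{prop:regularity} and Theorem~\ref{th:main} are completed in Section~\ref{sect:conclusion}.

\numberwithin{equation}{section}
\numberwithin{theor}{section}

\section{Preliminary results}\label{sect:prelim}

\subsection{Properties of $f$ and of minimizers}

The potential is non-degenerate on $\NN$ \cite[Section~2.1]{Can} and has quartic growth. Hence $\dist^2(Q,\NN)\le Cf(Q)$ on $\Sz$, and $f(Q)\le C\dist^2(Q,\NN)$ on bounded sets. The nearest-point projection $\varrho$ onto $\NN$ is smooth near $\NN$. Local minimizers solve a subcritical semilinear elliptic system, so they are smooth. We use the results of~\cite{Can} in the following form.

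\begin{theor}[{\cite[Theorem~1, Proposition~2, Section~4]{Can}}]\label{th:known}
 Let $Q_{\eps_n}$, with $\eps_n\to0$, be minimizers in a bounded Lipschitz domain $\Omega$ which satisfy~\eqref{H}. Along a subsequence, the following holds.
 \begin{enumerate}[label=(\roman*)]
 \item In $\Omega$, the measures $|\log\eps_n|^{-1}e_{\eps_n}(Q_{\eps_n})\dd x$ converge to $\kappa_*\HH^1|_{\Sl}$. The set $\Sl$ is locally a finite union of closed segments, an even number of which meet at each vertex.
 \item In $\Omega\setminus\Sl$, we have $Q_{\eps_n}\to Q_0$ in $H^1_\loc$ and $\eps_n^{-2}f(Q_{\eps_n})\to0$ in $L^1_\loc$.
 \item The singular set $\Spt$ of $Q_0$ in $\Omega\setminus\Sl$ is locally finite in $\Omega\setminus\Sl$, and the convergence is locally uniform in $\Omega\setminus(\Sl\cup\Spt)$.
 \item $Q_0$ is homotopically non-trivial on small loops around each segment.
 \end{enumerate}
\end{theor}

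\subsection{Director fields}

We write $\nabla'=(\partial_r,\partial_z)$, and we call \emph{vortices} the fields $Rm$ with $R\in\mathrm{SO}(3)$ constant. A director field only contains the frequencies $\pm\frac12,\pm\frac32,\dots$ in $\theta$. Therefore
\[
 \int_0^{2\pi}\left(|\partial_\theta u|^2-\tfrac14\right)\dd\theta\ge0 ,
\]
with equality exactly when $u(r,\cdot,z)$ is a vortex. In the definition of $\EE(u,V)$, the set $V$ is always axial and we integrate in $\theta$ first. Then $\EE(u,\cdot)$ is a non-negative measure which does not charge $L$, and $\EE(u,V)\ge\int_V|\nabla'u|^2$. On a connected set, only vortices have zero energy.

On a ball disjoint from $L$, a minimizing director field is an ordinary minimizing harmonic map into $\Sph$. Such maps have a discrete singular set. Sequences of them with bounded energy are precompact in $H^1_\loc$, and the convergence is smooth near the regular points of the limit (see \cite{SU,Luck} and \cite[Chapter~2]{Simon}).

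\section{Extension properties}\label{sect:extension}

\subsection{Extension of $Q$-tensors from a sphere}

The next lemma is of Luckhaus type~\cite{Luck}. It requires no smallness of the energy, because we allow a defect line through every face of the grid.

\begin{lemma}\label{lem:extension}
 Let $1\le\rho\le2$ and $0<\eps\le h\le1/2$. Let $g\colon\partial B_\rho\to\Sz$ be smooth, with $|g|\le M$ and tangential energy $F:=E_\eps(g,\partial B_\rho)$. Then $g$ has an extension $P\in H^1(B_\rho,\Sz)$ such that
 \[
  E_\eps(P,B_\rho)\le C(a,b,c,M)\left(hF+h^{-1}(1+|\log\eps|)\right).
 \]
\end{lemma}

\begin{proof}
 By averaging over rotations \cite[Section~3.3]{Can}, there is a grid on $\partial B_\rho$ whose $O(h^{-2})$ cells are uniformly bilipschitz to squares of side $h$, and whose $1$-skeleton carries an energy at most $CF/h$.

 Divide each edge into arcs $I$ of length comparable to $\eps$. At the endpoints of the arcs, let $\tilde g$ be a nearest point to $g$ in $\NN$. On each arc, extend $\tilde g$ as a shortest geodesic. The one-dimensional Sobolev inequality gives $(\operatorname{osc}_Ig)^2+\sup_I\dist^2(g,\NN)\le C\eps E_\eps(g,I)$. Hence
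 \begin{equation}\label{tildeg}
  \int_I\left(|\tilde g'|^2+\eps^{-2}|g-\tilde g|^2\right)\le CE_\eps(g,I).
 \end{equation}

 Let $P$ be a constant $P_0\in\NN$ on $\overline B_{\rho-h}$. The grid divides the remaining shell into prisms. Consider the lateral face below an edge $e$. In its outer strip of width $\eps/2$, interpolate linearly between $g$ and $\tilde g$. By~\eqref{tildeg}, this costs at most $C\eps E_\eps(g,e)$.

 On the boundary of the rest of the face, prescribe $\tilde g$ on the outer side, $P_0$ on the inner side, and shortest geodesics, chosen once for each vertex, on the radial sides. This is a loop $\gamma$ in $\NN$ with $h\int|\gamma'|^2\le C(hE_\eps(g,e)+1)$. Whatever its homotopy class, it can be filled with energy at most $C(h\int|\gamma'|^2+1+\log(h/\eps))$, by \cite[Section~3.1]{Can}.

 The total energy on the faces of the prisms is then at most $C(F+h^{-2}(1+|\log\eps|))$. Homogeneous extension inside each prism multiplies this bound by $Ch$.
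\end{proof}

\subsection{Cutting and joining director fields}

The value of the constant $\Lambda:=1+\pi^2/4$ in the next lemma is important.

\begin{lemma}\label{lem:cut}
 Let $U$ be open and axial, and let $\zeta\colon U\setminus L\to[0,1]$ be axial and locally Lipschitz. Let $G$ be a closed axial set, possibly empty, such that $\zeta=1$ near $G\setminus L$, and let $u$ be a director field on $U\setminus G$. Then there is a director field $w$ on $U$ which equals $u$ on $\{\zeta=0\}$, equals a vortex on $\{\zeta=1\}$, and satisfies
 \begin{equation}\label{cut}
  \EE(w,\{\zeta>0\})\le\EE(u,\{0<\zeta<1\})+\Lambda\int_{\{\zeta<1\}}\left(|\nabla\zeta|^2+\frac{\zeta^2}{4r^2}\right).
 \end{equation}
\end{lemma}

\begin{proof}
 For $u,v\in\Sph$ and $0\le t<1$, consider the M\"obius map
 \[
  M(u,v,t):=tv+\mu\,(u+tv)\in\Sph,\qquad \mu:=\frac{1-t^2}{|u+tv|^2},
 \]
 and set $M(u,v,1):=v$. It moves $u$ towards $v$ along a great circle, $M(u,v,0)=u$, and $M(-u,-v,t)=-M(u,v,t)$. As a function of $u$, it is conformal with factor $\mu$. With $x:=u\cdot v$, we have $|\partial_tM|^2=4(1-x^2)|u+tv|^{-4}$.

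 The derivative in $v$ is obtained by rotating $u$ and $v$ together and subtracting the derivative in $u$. If $v$ moves with unit speed along the great circle through $u$, then $M$ moves along that circle with speed $|1-\mu|$. If $v$ moves in the orthogonal direction, so does $M$, with speed $M\cdot v-\mu x=t(1+\mu)$.

 Let $\langle\cdot\rangle$ be the average over $v\in\Sph$, under which $x$ is uniform in $[-1,1]$. Then $\langle\mu^2\rangle=1$ and $\langle\mu\rangle=(1-t^2)t^{-1}\artanh t$. Moreover,
 \begin{align*}
  A(t)&:=\langle|\partial_tM|^2\rangle=\frac2{t^2}\left((1+t^2)\frac{\artanh t}{t}-1\right)=2\sum_{k\ge1}\left(\frac1{2k-1}+\frac1{2k+1}\right)t^{2k-2},\\
  B(t)&:=\tfrac12\left\langle(1-\mu)^2+t^2(1+\mu)^2\right\rangle=1+t^2-(1-t^2)^2\,\frac{\artanh t}{t}.
 \end{align*}
 The series shows that $A\ge8/3$ and $\int_0^1A=2(\frac{\pi^2}8+\frac12)=\Lambda$. Since $\artanh t\ge t+t^3/3$, we also have $B(t)\le\frac83t^2$. Define a locally Lipschitz function $t\colon U\setminus L\to[0,1]$ by $\int_0^t\sqrt A=\zeta\int_0^1\sqrt A$. As $(\int_0^1\sqrt A)^2\le\Lambda$, we obtain
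 \begin{equation}\label{AB}
  A(t)|\nabla t|^2\le\Lambda|\nabla\zeta|^2,\qquad B(t)\le\Big(\int_0^t\sqrt A\Big)^2\le\Lambda\zeta^2 .
 \end{equation}

 Set $w_R:=M(u,Rm,t)$, and average over $R\in\mathrm{SO}(3)$ at a point where $t<1$. The vector $v=Rm$ is uniform in $\Sph$. Given $v$, the vector $\partial_\theta v$ is uniform on the circle of radius $1/2$ in $T_v\Sph$. In $|\nabla w_R|^2$, the mixed terms that contain $\partial_\theta v$ therefore have zero mean. The mixed term in $\partial_iu$ and $\partial_it$ is a function of $x$ times $\partial_iu\cdot v$, so it has zero mean too. Thus
 \begin{equation}\label{average}
  \int_{\mathrm{SO}(3)}|\nabla w_R|^2\dd R=|\nabla u|^2+A(t)|\nabla t|^2+\frac{B(t)}{4r^2}.
 \end{equation}
 Apply this identity with $\min\{t,1-1/k\}$ in place of $t$, and let $k\to\infty$. By Fatou's lemma, $w_R$ is of class $H^1_\loc$ away from $G\cup L$ for almost every $R$. Near $G\setminus L$ it equals $Rm$, so it is a director field on $U$. It has no renormalized energy on $\{\zeta=1\}$. By~\eqref{AB} and~\eqref{average}, inequality~\eqref{cut} holds on average, hence for some admissible $R$.
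\end{proof}

We often use the lemma to remove a discontinuity on a compact axial set $G$. To do so, we take $\zeta:=\min\{1,(2-8\dist(\cdot,G)/r)^+\}$, and we say that we \emph{cut out} $G$. This changes $u$ only in $N(G):=\{\dist(\cdot,G)\le r/4\}$, which is compact and disjoint from $L$ if $G$ is. Since $|\nabla\zeta|\le10/r$, the last term in~\eqref{cut}, which we call the \emph{cost}, is at most $C\int_{N(G)\setminus G}r^{-2}\dd x$. In particular, for $0\le\delta\le\rho$, the cost is at most $C\rho$ for each of the sets
\begin{equation}\label{sets}
 \overline B_\rho\cap\{r\ge\delta\},\qquad\{\delta\le r\le\rho,\ z=z_0\},\qquad\{r=\delta,\ z_0\le z\le z_0+\rho\}.
\end{equation}
For a finite union of such sets, these bounds add up.

Two fields that are close to each other can be joined at a small cost. We use the projection argument of Hardt, Kinderlehrer and Lin~\cite{HKL}.

\begin{lemma}\label{lem:join}
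 Let $V\csubset\R^3\setminus L$ be open and axial, and let $\chi\colon V\to[0,1]$ be Lipschitz. Let $u_j,v_j$ be director fields which converge to the same field $u$ in $H^1(V)$. Then there are director fields $w_j\to u$ in $H^1(V)$ such that $w_j=u_j$ on $\{\chi=1\}$ and $w_j=v_j$ on $\{\chi=0\}$.
\end{lemma}

\begin{proof}
 Set $y_j:=\chi u_j+(1-\chi)v_j$, so that $|y_j|\le1$ and $y_j\to u$ in $H^1(V)$. For $|p|\le1/2$, let $\Pi(y,p)$ be the point where the half-line from $p$ through $y$ meets $\Sph$. This map is odd in $(y,p)$, it equals $y$ if $|y|=1$, and $|\nabla\Pi|\le C/|y-p|$ for $|y|\le1$.

 Take $p=p_1\cos\frac\theta2+p_2\sin\frac\theta2$, with $(p_1,p_2)$ uniform in the ball of radius $1/2$ in $\R^6$. At each point, $p$ has a bounded density in $\R^3$, so $|y_j-p|^{-2}$ has bounded mean. Hence we can choose $(p_1,p_2)$, depending on $j$, so that $w_j:=\Pi(y_j,p)$ is in $H^1(V)$ and
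 \[
  \int_{\{|y_j|<3/4\}}|\nabla w_j|^2\le C\int_{\{|y_j|<3/4\}}\left(1+|\nabla y_j|^2\right)\to0 .
 \]
 On $\{|y|\ge3/4\}$ the map $\Pi$ is smooth, and $\Pi(u,p)=u$ for every $p$. The convergence $w_j\to u$ in $H^1(V)$ follows.
\end{proof}

\section{Compactness of Landau-de Gennes minimizers}\label{sect:compactness}

\subsection{Universal bounds: Proof of Proposition~\ref{prop:universal}}

By scaling, we take $\rho=1$. The Euler-Lagrange system gives $\eps^2\Delta|Q|^2\ge c|Q|^4-C$. For $K=K(a,b,c)$ large enough, $K(9-|x|^2)^{-2}$ is a supersolution in $B_3$, so it bounds $|Q|^2$. Interior estimates then yield $|Q|+\eps|\nabla Q|\le C$ on $\overline B_2$. This settles the case $\eps\ge1/2$.

For $\eps<1/2$, set $\ell:=1+|\log\eps|$ and $y(s):=E_\eps(Q,B_s)$ for $1<s<2$. Then $y'\le C\eps^{-2}$. We apply Lemma~\ref{lem:extension} on $\partial B_s$, taking for $h$ the point of $[\eps,1/2]$ closest to $(\ell/y'(s))^{1/2}$. (A mesh size that depends on the energy is also used in~\cite{CFW1}.) Minimality gives
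\[
 y\le C\left((\ell y')^{1/2}+\ell+\eps y'\right)\le C_1(\ell y')^{1/2}+C_1\ell .
\]
We conclude as in \cite{HKL,Can}. If $y(1)>2C_1\ell$, then $(-1/y)'\ge(4C_1^2\ell)^{-1}$ on $(1,2)$, and so $y(1)\le4C_1^2\ell$. \qed

\subsection{The limit map}\label{subsect:limit}

Let $Q_n:=Q_{\eps_n}$ be as in Theorem~\ref{th:main}. By Proposition~\ref{prop:universal}, \eqref{H} holds on every smooth domain compactly contained in $\Omega$. A diagonal argument shows that the conclusions of Theorem~\ref{th:known} hold in $\Omega$.

Let $V\subseteq\Omega\setminus(\Sl\cup\Spt)$ be compact, and let $\chi$ be a Lipschitz function with values in $[0,1]$. For large $n$, define on $V$
\begin{equation}\label{Jn}
 J_n:=\varrho\big(\chi Q_n+(1-\chi)Q_0\big)+\chi\big(Q_n-\varrho(Q_n)\big).
\end{equation}
This map equals $Q_n$ where $\chi=1$ and $Q_0$ where $\chi=0$. Moreover $J_n\to Q_0$ in $H^1$ and $f(J_n)\le Cf(Q_n)$. Hence $E_{\eps_n}(J_n,V)\to\frac12\int_V|\nabla Q_0|^2$.

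Suppose that an $\NN$-valued map $P$ agrees with $Q_0$ outside a compact set $K\subseteq\Omega\setminus\Sl$. Choose a smooth open set $U$ with $K\subseteq U\csubset\Omega\setminus\Sl$ and $\partial U\cap\Spt=\emptyset$. Join $P$ to $Q_n$ by~\eqref{Jn} in a thin collar of $\partial U$. The minimality of $Q_n$ gives, in the limit, $\int_U|\nabla Q_0|^2\le\int_U|\nabla P|^2$. This proves Theorem~\ref{th:main}(i).

\subsection{The line defects are straight and disjoint}

The following is a local version of the minimality results in \cite{CO,BSV,CFW2}.

\begin{lemma}\label{lem:length}
 Let $B\csubset\Omega$ be a ball whose boundary is transverse to $\Sl$ and avoids $\Spt$ and the vertices of $\Sl$. Let $S\subseteq\overline B$ be a finite union of segments, such that both $S\cap\partial B$ and the boundary of $S$ modulo $2$ equal $\Sl\cap\partial B$. Then $\HH^1(\Sl\cap B)\le\HH^1(S)$.
\end{lemma}

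\begin{proof}
 Let $V_\delta$ be the union of the balls of small radius $\delta$ centred at the vertices of $S$, including those on $\partial B$. Let $X$ be $\overline B\setminus V_{\delta/2}$ with thin disjoint tubes around the segments of $S$ removed. Prescribe $Q_0$ on $X\cap\partial B$, and $s_*(m^{\otimes2}-\frac13\Id)$, in adapted coordinates, on the lateral surface of each tube.

 By Theorem~\ref{th:known}(iv), the homotopy class of these data along any loop is the linking number of the loop with $S$, modulo $2$. So they lift to an odd $\Sph$-valued map, on the corresponding part of the double cover of $X$ defined by this linking number. Since $\Sph$ is simply connected, the lift has an odd Lipschitz extension to the $2$-skeleton of a triangulation. Extending homogeneously in the $3$-cells, we obtain a map in $H^1(X,\NN)$ that does not depend on $n$.

 Inside the tubes we use $\min\{1,r/\eps_n\}\,s_*(m^{\otimes2}-\frac13\Id)$, whose energy per unit length is $\kappa_*|\log\eps_n|+O(1)$. In a thin shell outside $B$, with $V_{\delta/2}$ removed, we pass from $Q_0$ to $Q_n$ by~\eqref{Jn}, with bounded energy. Beyond the shell we keep $Q_n$.

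 For large $n$, the resulting map has energy at most $C\delta|\log\eps_n|$ in $V_\delta\setminus V_{\delta/2}$, with $C$ independent of $\delta$. Around each vertex there is therefore a sphere, of radius between $\delta/2$ and $\delta$, which carries an energy at most $C|\log\eps_n|$. We extend homogeneously inside it, with energy at most $C\delta|\log\eps_n|$. Comparing with $Q_n$ and letting $n\to\infty$ gives $\HH^1(\Sl\cap B)\le\HH^1(S)+C\delta$.
\end{proof}

\begin{lemma}\label{lem:straight}
 If $x_0\in\Sl$ and $B_\rho(x_0)\subseteq\Omega$, then $\Sl\cap B_{\rho/20}(x_0)$ is a diameter.
\end{lemma}

\begin{proof}
 Any two segments that meet at a vertex point in opposite directions. Otherwise, in a small ball, we could replace two radii by a chord, against Lemma~\ref{lem:length}. So exactly two segments meet at each vertex, and $\Sl$ meets any ball $B\csubset\Omega$ in finitely many disjoint chords.

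 Take $x_0=0$ and a generic $s\in(\rho/2,\rho)$. One chord of $B_s$ is a diameter $[-p,p]$. Suppose that another chord $[q,q']$ meets $B_{\rho/20}$. Then $|q+q'|\le s/5$ and $|q-q'|\ge1.98s$, and we may assume $p\cdot q\ge0$. It follows that
 \[
  |p-q|+|p+q'|\le2\sqrt2\,s+s/5<3.98s .
 \]
 Replacing the two chords by $[p,q]$ and $[-p,q']$, modulo $2$, contradicts Lemma~\ref{lem:length}.
\end{proof}

\section{Minimizing director fields}\label{sect:director}

In this section $U$ is $\R^3$ or a ball centred on $L$. All balls are centred on $L$.

\subsection{Comparison with fields that differ near the axis}

\begin{lemma}\label{lem:bound}
 If $u$ is minimizing in $U$ and $\overline B_{4\rho/3}(x)\subseteq U$, then $\EE(u,B_\rho(x))\le C\rho$.
\end{lemma}

\begin{proof}
 Cut out $G:=\overline B_\rho(x)\cap\{r\ge\delta\}$. The resulting field differs from $u$ only in a compact subset of $U\setminus L$. Minimality and~\eqref{cut} give $\EE(u,G)\le C\rho$. Now let $\delta\to0$.
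\end{proof}

Hence $\EE(u,\cdot)$ is finite on compact subsets of $U$. We show next that $u$ is minimal in a much larger class. The reason is that $L$ has zero capacity, so a vortex can be rotated near $L$ at almost no cost.

\begin{lemma}\label{lem:cross}
 Let $u$ be minimizing in $U$, and let $v$ be a director field which equals $u$ outside a ball $B\csubset U$. Then $\EE(u,B)\le\EE(v,B)$.
\end{lemma}

\begin{proof}
 \emph{Step 1.} Fix $0<\delta<1/10$ and set $T_s:=\{r<s,\ 0<z<1\}$. We claim that there are $\gamma>0$ and $\kappa\in(0,\delta/4)$ with the following property. For any director fields $u,v$ with $\EE(u,T_1)+\EE(v,T_1)\le\gamma$, there is a director field $w$ on $T_\delta$ such that
 \[
  w=u\ \text{ for }r<\kappa,\qquad w=v\ \text{ for }r>3\delta/4,\qquad\EE(w,T_\delta)\le\delta .
 \]
 Choose $\kappa$ and a Lipschitz function $\lambda(r)$, equal to $0$ for $r\le\kappa$ and to $1$ for $r\ge\delta/4$, such that $4\pi^3\int\lambda'^2\,r\dd r\le\delta/2$. A logarithmic cut-off will do.

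 If the claim fails, there are counterexamples $u_j,v_j$ whose energies tend to zero. Along a subsequence, they converge weakly in $H^1(T_1\setminus T_{\delta/4})$ to vortices $u_\infty,v_\infty$. The norms converge, so the convergence is strong. Write $v_\infty=e^\Xi u_\infty$, where $\Xi$ is skew-symmetric with operator norm at most $\pi$. The fields $\tilde u_j:=e^{\lambda(r)\Xi}u_j$ satisfy $\EE(\tilde u_j,T_\delta)\le2\EE(u_j,T_\delta)+\delta/2$, and they converge to $v_\infty$ for $r>\delta/4$. Joining $\tilde u_j$ to $v_j$ by Lemma~\ref{lem:join}, we reach a contradiction.

 \emph{Step 2.} We may assume that $\EE(v,B)<\infty$. Take a compact segment $J\subseteq L\cap U$ that contains $\overline B\cap L$ in its interior, and divide it into intervals $I$ of equal small length $\rho$. Call $I$ \emph{good} if the sum of the energies of $u$ and $v$ in $\{r<\rho,\ z\in I\}$ is at most $\gamma\rho$, and \emph{bad} otherwise. The energies in $\{r<\rho,\ z\in J\}$ tend to zero as $\rho\to0$. Hence so does the total length of the bad intervals.

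 We modify $v$ in each cylinder $\{r<\delta\rho,\ z\in I\}$. If $I$ is good, we use the rescaled field from Step~1. If $I$ is bad, we use $u$. The new field equals $u$ near $L$, and its energy exceeds that of $v$ by at most $\delta|J|+o(1)$.

 It may jump only across the annuli $\{\kappa\rho\le r\le\delta\rho,\ z\in\partial I\}$ and across the lateral surfaces of the bad cylinders. We cut out the union of these sets. By~\eqref{sets}, the cost is at most $C\delta|J|+o(1)$. The final field agrees with $u$ outside a compact subset of $U\setminus L$. Therefore $\EE(u,B)\le\EE(v,B)+C\delta|J|+o(1)$. Let $\rho\to0$, and then $\delta\to0$.
\end{proof}

\subsection{Monotonicity and compactness}

We compare $u$ in $B_\rho$ with the homogeneous extension of its trace, which Lemma~\ref{lem:cross} allows. For almost every $\rho$ this gives
\[
 \EE(u,B_\rho)\le\rho\left(\frac{\mathrm d}{\mathrm d\rho}\EE(u,B_\rho)-\int_{\partial B_\rho}|\partial_\nu u|^2\right),
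\]
that is,
\begin{equation}\label{monotonicity}
 \frac{\mathrm d}{\mathrm d\rho}\,\frac{\EE(u,B_\rho)}{\rho}\ge\frac1\rho\int_{\partial B_\rho}|\partial_\nu u|^2 .
\end{equation}
The same holds at any centre on $L$.

\begin{lemma}\label{lem:compact}
 Let $u_j$ be minimizing in $B_2$. A subsequence converges in $H^1_\loc(B_1\setminus L)$ to a field $u$ which is minimizing in $B_1$, and $\EE(u_j,B_\rho)\to\EE(u,B_\rho)$ for every $\rho<1$.
\end{lemma}

\begin{proof}
 The energies in $B_1$ are bounded by Lemma~\ref{lem:bound}. Strong convergence away from $L$ follows from the compactness of minimizing harmonic maps, and $\EE(u,B_1)<\infty$ by Fatou's lemma. Given a competitor for $u$, we join it to $u_j$ by Lemma~\ref{lem:join}, in a region where it equals $u$. This shows that $u$ is minimizing.

 It remains to exclude concentration on $L$. Fix $\rho<\rho'<1$ and, for small $\delta$, set $T:=\{r<\delta,\ |z|<\rho'\}$. Inside $T$, replace $u_j$ by $u$, joining the two fields by Lemma~\ref{lem:join} in $\{\delta/2<r<\delta\}$. Then cut out the two bases of $T$, at a cost $C\delta$. Lemma~\ref{lem:cross} gives
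 \[
  \limsup_{j\to\infty}\EE(u_j,T)\le\EE(u,T)+C\delta ,
 \]
 and the right-hand side tends to zero with $\delta$.
\end{proof}

\subsection{Small energy implies regularity up to the axis}

\begin{lemma}\label{lem:small}
 There is $\eta_0>0$ with the following property. If $u$ is minimizing in $B_1$ and $\EE(u,B_1)\le\eta_0$, then $u$ is smooth in $B_{1/32}\setminus L$ and satisfies~\eqref{expansion} there with $\rho=1$. Moreover $R\in C^{1,\alpha}$ for every $\alpha<1$.
\end{lemma}

\begin{proof}
 \emph{Step 1: closeness to vortices.} We write $y=(r,z)$, and we work in the region $0<r\le1/16$, $|z|\le1/2$. By~\eqref{monotonicity}, $\EE(u,B_s(x))\le2\eta_0s$ for $x\in L\cap\overline B_{1/2}$ and $s\le1/2$. Fix a small $\eta>0$. If $\eta_0$ is small enough, Lemma~\ref{lem:compact} shows that $u$ is smooth on each ring $\{|y'-y|\le3r/4\}$, and is $\eta$-close there to a vortex, in the scale-invariant $C^4$ norm. Set
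 \[
  D(y):=\min_{R\in\mathrm{SO}(3)}\ \sup_{|y'-y|\le r/2,\ \theta}|u-Rm|\le\eta .
 \]
 The difference between $u$ and the optimal vortex solves a linear elliptic system. Its derivatives of order $k\le3$ at $y$ are therefore $O(D/r^k)$.

 Let $R(y)m$ be the vortex closest to $u(y,\cdot)$ in $L^2(0,2\pi)$. The map $y\mapsto R(y)$ is smooth. With $m^\perp:=2m'$, write
 \[
  v:=R^{-1}u=\sqrt{1-p^2-q^2}\;m+p\,m^\perp+q\,e_3,\qquad R^{-1}\partial_iR=\xi_i\times{}\quad(i=r,z).
 \]
 Derivatives of order $k\le2$ of $p,q$ are $O(D/r^k)$, and $r|\xi|+r^2|\nabla'\xi|=O(D)$. By the choice of $R$, the loop $v(y,\cdot)$ is orthogonal to $e\times m$ for every $e\in\R^3$. This means that the periodic function $p$ has zero mean in $\theta$, and that the antiperiodic function $q$ has no frequency $\pm\frac12$.

 \emph{Step 2: a differential inequality.} Expanding the equation $\Delta u=(\Delta u\cdot u)u$, we find
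 \[
  (\Delta p)\,m^\perp+\Big(\Delta q+\frac q{4r^2}\Big)e_3+\Big(\partial_r\xi_r+\frac{\xi_r}r+\partial_z\xi_z\Big)\times m=O(D^2/r^2).
 \]
 The first two terms are orthogonal in $L^2(0,2\pi)$ to all the loops $e\times m$. Hence
 \begin{equation}\label{pq}
  \Delta p=O(D^2/r^2),\qquad\Delta q+\frac q{4r^2}=O(D^2/r^2).
 \end{equation}

 To control $\xi$, consider the currents $j_i:=\int_0^{2\pi}u\times\partial_iu\dd\theta=O(D/r)$, for $i=r,z$. The conservation law $\operatorname{div}(u\times\nabla u)=0$ gives
 \begin{equation}\label{divcurl}
  \partial_r(rj_r)+\partial_z(rj_z)=0,\qquad\partial_rj_z-\partial_zj_r=2\int_0^{2\pi}\partial_ru\times\partial_zu\dd\theta=O(D^2/r^2).
 \end{equation}
 So there is an $\R^3$-valued function $\psi$ with $\partial_r\psi=rj_z$ and $\partial_z\psi=-rj_r$, which is Lipschitz up to $r=0$. Since $\iint|\nabla'\psi|^2r^{-1}\dd r\dd z\le C\EE(u,B_1)<\infty$, the function $\psi$ is constant on $r=0$. We take this constant to be zero. Then $h:=\psi/r$ satisfies
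 \begin{equation}\label{h}
  |h(r,z)|\le C\sup_{r'\le r}D(r',z),\qquad\LL h=O(D^2/r^2),\qquad\LL:=\partial_r^2+\frac1r\partial_r+\partial_z^2-\frac1{r^2}.
 \end{equation}

 Set $\beta(y):=(|h|^2+\|p\|^2+\|q\|^2)^{1/2}$, with norms in $L^2(0,2\pi)$. By Step~1, $\|\partial_\theta p\|^2\ge\|p\|^2$ and $\|\partial_\theta q\|^2-\frac14\|q\|^2\ge2\|q\|^2$. Thus \eqref{pq} and~\eqref{h} imply
 \begin{equation}\label{beta}
  \LL\beta\ge-CD^2/r^2\qquad\text{where }\beta>0 .
 \end{equation}

 Conversely, interior estimates for \eqref{pq} and~\eqref{h} bound $h,p,q$, and $r$ times their gradients, by the local supremum of $\beta+D^2$. They bound $r|j|$ as well. Moreover,
 \begin{equation}\label{jxi}
  R^{-1}j_i=\int_0^{2\pi}v\times(\xi_i\times v+\partial_iv)\dd\theta=\operatorname{diag}(\pi,\pi,2\pi)\,\xi_i+O(D^2/r),
 \end{equation}
 because the terms which are linear in $p,q$ integrate to zero. This bounds $r|\xi|$, and hence the oscillation of $R$. We conclude that
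 \begin{equation}\label{recover}
  D(y)\le C\sup_{|y'-y|\le3r/4}(\beta+D^2).
 \end{equation}

 \emph{Step 3: decay.} For $|z_0|\le1/4$ and $s\le1/16$, let $Z_s:=\{0<r<s,\ |z-z_0|<s\}$ and $\Phi(s):=\sup_{Z_s}D$. Then $\beta\le C\Phi(s)$ in $Z_s$. Given $|z_1-z_0|<s/2$, consider
 \[
  \Psi:=s^{-2}\left((z-z_1)^2+2sr-r^2\right)\qquad\text{on }\{0<r<s,\ |z-z_1|<s/2\}.
 \]
 We have $\Psi\ge0$ and $\LL\Psi\le0$, and $\Psi\ge1/4$ on the three sides other than $r=0$. Also $\LL1=-r^{-2}$ and $\LL(1/r)=0$. By~\eqref{beta} and the maximum principle, $\beta\le C\Phi(s)\Psi+C\Phi(s)^2+\delta/r$ for every $\delta>0$. Letting $\delta\to0$ and taking $z=z_1$, we obtain
 \[
  \beta\le C\Phi(s)\left(r/s+\eta\right)\qquad\text{in }Z_{s/2}.
 \]
 By~\eqref{recover}, $\Phi(\lambda s)\le C(\lambda+\eta)\Phi(s)$ for $\lambda\le1/4$. Choose first $\lambda$ and then $\eta$ so that $C(\lambda+\eta)\le\lambda^{3/4}$. Iteration gives $D\le Cr^{3/4}$ for $|z|\le1/4$.

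 Now $\LL\beta\ge-Cr^{-1/2}$, while $\LL(r-r^{3/2})=-\frac54r^{-1/2}$. The barrier $C(\Psi+r-r^{3/2})+\delta/r$, with $s=1/16$, yields $\beta\le Cr$ for $|z|\le1/8$. By~\eqref{recover}, $D\le Cr$ for $r<1/32$ and $|z|<1/16$. Hence $\nabla'u$ and $\xi$ are bounded, $R$ is Lipschitz up to $r=0$, and~\eqref{expansion} holds with $R(z):=R(0,z)$.

 \emph{Step 4: regularity of $R$.} Each component of $j_re_r+j_ze_z$ is a bounded vector field in three dimensions. By~\eqref{divcurl}, it has zero divergence and bounded curl off $L$. The same is true across $L$, because $L$ has codimension two. So $j_z$ is locally $C^{0,\alpha}$ for every $\alpha<1$, by the Calder\'on-Zygmund estimates. By~\eqref{jxi}, $\partial_zR(r,\cdot)$ converges locally uniformly to a $C^{0,\alpha}$ function as $r\to0$.
\end{proof}

\section{Tangent maps: Proof of Proposition~\ref{prop:tangent}}\label{sect:tangent}

Throughout the section, $u$ is a homogeneous minimizing director field in $\R^3$, and $W=\EE(u,B_1)$. This number is finite by Lemma~\ref{lem:bound}.

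\subsection{The upper bound}

Let $\zeta$ be as in Lemma~\ref{lem:cut}, with bounded support and $\zeta=1$ on $B_1$. Lemmas~\ref{lem:cut} and~\ref{lem:cross} give
\begin{equation}\label{capacity}
 W\le\Lambda\int_{\R^3\setminus B_1}\left(|\nabla\zeta|^2+\frac{\zeta^2}{4r^2}\right).
\end{equation}
Let $\vartheta\in(0,\pi)$ be the polar angle, and expand $\sqrt{\sin\vartheta}=\sum_{k\text{ odd}}c_k\sin k\vartheta$. The functions $Y_k:=\sin k\vartheta/\sqrt{\sin\vartheta}$ are orthogonal on $\Sph$, with squared norm $\pi^2$. They are eigenfunctions of $-\Delta_{\Sph}+(4\sin^2\vartheta)^{-1}$, with eigenvalues $k^2-\frac14$. For $|x|\ge1$ we take
\[
 \zeta:=\sum_{k\text{ odd}}c_k\,|x|^{-k-1/2}\,Y_k .
\]
This function solves $\Delta\zeta=\zeta/(4r^2)$ and equals $1$ on $\partial B_1\setminus L$, so it is locally Lipschitz away from $L$. Truncating it to $[0,1]$ does not increase the integral in~\eqref{capacity}. Cutting it off at infinity increases the integral by an arbitrarily small amount. Integrating term by term, we obtain
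\[
 W\le\Lambda\pi^2\sum_{k\text{ odd}}\left(k+\tfrac12\right)c_k^2 .
\]
Parseval's identity gives $\sum c_k^2=4/\pi$. Integrating the derivative of $\sin^{3/2}\vartheta\,\sin(k+1)\vartheta$ over $(0,\pi)$, we find $(k+\frac52)c_{k+2}=(k-\frac12)c_k$. Hence
\[
 2kc_k^2=\left(k+\tfrac12\right)^2c_k^2-\left(k+\tfrac52\right)^2c_{k+2}^2 ,
\]
and summing gives $\sum kc_k^2\le\frac98c_1^2\le\frac98\cdot\frac4\pi$. Therefore $W\le4\pi\Lambda\left(\frac98+\frac12\right)=\frac{13}2\pi\Lambda$, which is (i).

\subsection{Reduction to the sinh-Gordon equation}

The singular set of $u$ in $\R^3\setminus L$ is discrete and invariant under dilations, so it is empty. If $x\in L$ and $|x|=1$, then $\EE(u,B_s(x))=o(s)$, by homogeneity and the finiteness of $W$. Thus Lemma~\ref{lem:small} applies near both poles of the unit sphere.

On the sphere, we use the conformal coordinates $(\tau,\varphi)$ given by $z=\tanh2\tau$, $r=1/\cosh2\tau$ and $\theta=2\varphi$. Then $u$ is a harmonic map of $(\tau,\varphi)$, it changes sign under $\varphi\mapsto\varphi+\pi$, and
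\[
 W=\int_{\R}\int_0^\pi\left(|u_\tau|^2+|u_\varphi|^2-1\right)\dd\varphi\dd\tau,\qquad|u_\tau|+\big||u_\varphi|-1\big|\le Ce^{-2|\tau|}.
\]
The Hopf differential $|u_\varphi|^2-|u_\tau|^2+2i\,u_\tau\cdot u_\varphi$ is holomorphic and periodic, and it tends to $1$ at both ends. So it equals $1$. With $\mathbf e_1:=u_\varphi/|u_\varphi|$ and $\mathbf e_2:=u\times\mathbf e_1$, there is then a smooth function $\omega$ such that
\[
 u_\varphi=\cosh\omega\;\mathbf e_1,\qquad u_\tau=\sinh\omega\;\mathbf e_2 .
\]
The identities $u_{\varphi\tau}=u_{\tau\varphi}$ and $u\times\Delta u=0$ give $\partial_\tau\mathbf e_1\cdot\mathbf e_2=\omega_\varphi$ and $\partial_\varphi\mathbf e_1\cdot\mathbf e_2=-\omega_\tau$. The Gauss equation follows, and altogether
\begin{equation}\label{sinh}
 \omega_{\tau\tau}+\omega_{\varphi\varphi}+\sinh\omega\cosh\omega=0,\qquad\omega(\tau,\varphi+\pi)=-\omega(\tau,\varphi),\qquad|\omega|\le Ce^{-2|\tau|}.
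\end{equation}
Moreover, $W=\int_\R\int_0^{2\pi}\sinh^2\omega\dd\varphi\dd\tau$. Hence (ii) is a consequence of the next lemma.

\subsection{The lower bound}

\begin{lemma}\label{lem:gap}
 If $\omega\not\equiv0$ is a smooth solution of~\eqref{sinh}, then $\displaystyle\int_\R\int_0^{2\pi}\sinh^2\omega\dd\varphi\dd\tau\ge16\sqrt2\,\pi$.
\end{lemma}

The linear system used in the proof is the classical one for Ribaucour transformations; see e.g.~\cite{CFT}. The underlying idea is that any non-zero solution contains a soliton, whose removal lowers the energy by a definite amount.

\begin{proof}
 We work on $\R\times(\R/2\pi\mathbb Z)$, and we set $\lambda_k:=\sqrt{k^2-1}$. Only odd frequencies $k$ occur in $\omega$. By elliptic estimates, any exponential bound on $\omega$ holds for its derivatives too.

 \emph{Step 1: the leading term at $+\infty$.} Let $\gamma$ be a positive even integer. For odd $k$ and real $\xi$, we have $|(\xi+i\gamma)^2+\lambda_k^2|\ge|\gamma^2-\lambda_k^2|\ge2\gamma$. By the Fourier transform,
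 \[
  2\gamma\,\|e^{\gamma\tau}w\|_{L^2}\le\|e^{\gamma\tau}(\Delta+1)w\|_{L^2}
 \]
 for every smooth $w$ with odd frequencies which decays, with its derivatives, faster than any exponential. Suppose that $\omega$ decays that fast as $\tau\to+\infty$. Take $w=\chi(\tau)\omega$, where $\chi=0$ for $\tau\le\tau_0-1$ and $\chi=1$ for $\tau\ge\tau_0$. Since $|(\Delta+1)\omega|\le C|\omega|$, we get $\|e^{\gamma\tau}w\|_{L^2}\le Ce^{\gamma\tau_0}$ for large $\gamma$. So $\omega=0$ for $\tau>\tau_0$. As $\tau_0$ is arbitrary, this is a contradiction.

 Hence the supremum $\gamma_*\ge2$ of the exponential decay rates of $\omega$ at $+\infty$ is finite. Then $(\Delta+1)\omega=O(\omega^3)$ decays at any rate below $3\gamma_*$. We solve this equation frequency by frequency. Up to an error that decays at a rate larger than $\gamma_*$, the function $\omega$ is a finite sum of decaying solutions of $(\Delta+1)w=0$. This sum is not zero, by the definition of $\gamma_*$, and it does not contain the frequency $k=1$, because $\lambda_1=0$. Thus, for some odd $k\ge3$, some $A\ne0$ and $\lambda:=\lambda_k$,
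 \begin{equation}\label{leading}
  \omega=Ae^{-\lambda\tau}\cos(k\varphi-\varphi_0)+o(e^{-\lambda\tau})\qquad\text{in }C^1,\text{ as }\tau\to+\infty .
 \end{equation}

 \emph{Step 2: a bound state.} Write $\mathsf c:=\cosh\omega$ and $\mathsf s:=\sinh\omega$. For $X=(\alpha,\beta,P,Z)\in\R^4$, consider the system
 \begin{equation}\label{Lax}
 \begin{aligned}
  \alpha_\varphi&=-\omega_\tau\beta-k\mathsf cP+\lambda\mathsf sZ,&\qquad\alpha_\tau&=\omega_\varphi\beta,\\
  \beta_\varphi&=\omega_\tau\alpha,&\beta_\tau&=-\omega_\varphi\alpha-k\mathsf sP+\lambda\mathsf cZ,\\
  P_\varphi&=k\mathsf c\alpha,&P_\tau&=k\mathsf s\beta,\\
  Z_\varphi&=\lambda\mathsf s\alpha,&Z_\tau&=\lambda\mathsf c\beta .
 \end{aligned}
 \end{equation}
 Cross-differentiation shows that it is compatible, by~\eqref{sinh} and $k^2-\lambda^2=1$. It preserves the Lorentz form $\langle X,X\rangle:=\alpha^2+\beta^2+P^2-Z^2$. Let $M(\tau,\varphi)\in\mathrm{SO}^+(3,1)$ be the monodromy from $(\tau,\varphi)$ to $(\tau,\varphi+2\pi)$. The monodromies at different points are conjugate, through the solution operator of~\eqref{Lax}.

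 When $\omega=0$, the $\varphi$-system rotates $(\alpha,P)$ with integer angular speed $k$. Therefore $M\to\Id$ as $|\tau|\to\infty$, and so $M$ is unipotent.

 However, $M\ne\Id$. Indeed, for large $\tau$ there is a solution of the $\varphi$-system with $\alpha=\cos(k\varphi-\varphi_0)+O(e^{-\lambda\tau})$ on $[0,2\pi]$. By~\eqref{leading}, its component $Z$ increases over a period by $\pi\lambda Ae^{-\lambda\tau}(1+o(1))\ne0$.

 A unipotent element of $\mathrm{SO}^+(3,1)$ other than the identity is a null rotation. Hence there is a unique null vector $X(\tau,\varphi)$ with $Z>0$ such that
 \[
  (M-\Id)^2=-\langle X,\cdot\,\rangle X .
 \]
 By uniqueness, $X$ is a $2\pi$-periodic solution of~\eqref{Lax}. Since $M\to\Id$, it tends to zero as $|\tau|\to\infty$.

 The $\tau$-system is an integrable perturbation of a constant diagonalizable system, with eigenvalues $\mu=0,0,\pm\lambda$. By Levinson's theorem \cite[Chapter~3]{CL}, at each end it has a basis of solutions $e^{\mu\tau}(v+o(1))$, where $v$ ranges over a basis of eigenvectors. It follows that $|X|\le Ce^{-\lambda|\tau|}$. This bound is uniform in $\varphi$, because the $\varphi$-system has bounded coefficients.

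 \emph{Step 3: the energy.} Set $U_\pm:=Z/\lambda\pm P/k$. These functions are positive, since $|P|\le Z$ and $\lambda<k$. From~\eqref{Lax},
 \[
  \partial_\varphi U_\pm=\pm e^{\pm\omega}\alpha,\qquad\partial_\tau U_\pm=e^{\pm\omega}\beta,\qquad\Delta U_\pm=e^{\pm2\omega}(\lambda Z\mp kP).
 \]
 Using $\alpha^2+\beta^2=Z^2-P^2$ and $k^2-\lambda^2=1$, we deduce
 \[
  \Delta\log U_\pm=\frac{e^{\pm2\omega}}4\left(\frac{U_\mp^2}{U_\pm^2}-1\right).
 \]
 Adding the two identities and using $x+1/x\ge2$, we get
 \[
  \Delta\log(U_+U_-)\ge\frac{1-\cosh2\omega}2=-\sinh^2\omega .
 \]
 Let $H(\tau):=\int_0^{2\pi}\log(U_+U_-)\dd\varphi$. By Step~2, $H(\tau)\le C-4\pi\lambda|\tau|$. For $T>0$ we therefore have
 \[
  C-8\pi\lambda T\ge H(T)+H(-T)-2H(0)=\int_{-T}^T(T-|\tau|)H''\dd\tau\ge-T\int_\R\int_0^{2\pi}\sinh^2\omega\dd\varphi\dd\tau .
 \]
 Dividing by $T$ and letting $T\to\infty$, we see that the integral is at least $8\pi\lambda\ge8\pi\sqrt8=16\sqrt2\,\pi$.
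\end{proof}

This completes the proof of Proposition~\ref{prop:tangent}.

\section{Structure of the defects: Proofs of Proposition~\ref{prop:regularity} and Theorem~\ref{th:main}}\label{sect:conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:regularity}]
 Let $u$ be minimizing in a ball centred at the origin. By~\eqref{monotonicity}, the limit $\Theta:=\lim_{s\to0}s^{-1}\EE(u,B_s)$ exists. By Lemma~\ref{lem:compact}, a sequence of blow-ups $u(s_j\,\cdot)$ converges to a field $u_0$ which is minimizing in $\R^3$ and satisfies $\EE(u_0,B_s)=\Theta s$ for every $s$. By~\eqref{monotonicity}, $u_0$ is homogeneous. Proposition~\ref{prop:tangent} then gives $\Theta=0$.

 We claim that there is an absolute $s_0\in(0,1)$ such that $\EE(u,B_{s_0})\le\eta_0s_0$ for every $u$ which is minimizing in $B_1$. If not, there are such fields $u_j$ with $\EE(u_j,B_{1/j})>\eta_0/j$. By~\eqref{monotonicity} and Lemma~\ref{lem:compact}, a subsequence converges near the origin to a minimizing field with $\Theta\ge\eta_0$. We have just seen that this is impossible. The proposition now follows from Lemma~\ref{lem:small}, by scaling.
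\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
 Part (i) was proved in Section~\ref{subsect:limit}. Let $B_\rho(x_0)\subseteq\Omega$, and suppose first that $x_0\in\Sl$. By Lemma~\ref{lem:straight}, $\Sl\cap B_{\rho/20}(x_0)$ is a diameter, which we take as the axis $L$. Removing the discrete set $\Spt$ from $B_{\rho/20}(x_0)\setminus L$ does not change its fundamental group. By Theorem~\ref{th:known}(iv), we can thus write $Q_0=s_*(u^{\otimes2}-\frac13\Id)$ for a director field $u$. Since $|\nabla Q_0|^2=2s_*^2|\nabla u|^2$, part (i) shows that $u$ is minimizing. Proposition~\ref{prop:regularity} gives (ii) and (iii) at $x_0$, with some absolute constant $\sigma_1\le1/20$ in place of $\sigma$.

 Suppose now that $x_0\in\Spt$. Then $B_{\sigma_1\rho/2}(x_0)$ contains no point $x_1\in\Sl$. Otherwise, the previous case applied to $B_{\rho/2}(x_1)$ would show that $Q_0$ is smooth at $x_0$. So, in $B_{\sigma_1\rho/2}(x_0)$, the map $Q_0$ lifts to a minimizing harmonic map into $\Sph$. Almgren and Lieb \cite[Theorem~2.1]{AL} proved that there is an absolute $\sigma_2>0$ with this property: if a minimizing harmonic map $B_s(x_0)\to\Sph$ is singular at $x_0$, then it has no other singular point in $B_{\sigma_2s}(x_0)$. The theorem follows, with $\sigma:=\sigma_1\sigma_2/2$.
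\end{proof}

\end{document}
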